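# The Half-Plane Property and Charge Fluctuations in the Two-Dimensional One-Component Plasma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generating polynomial of a planar Coulomb gas has the half-plane property at every inverse temperature $0<\beta\le2$, and that this range cannot be enlarged. The proof starts from a determinant at $\beta=2$ and lowers $\beta$ by building a dielectric out of additional charges. We apply the result to the two-dimensional one-component plasma. For every $0<\beta\le 2$ we show that the bulk thermodynamic limit exists and is mixing, that the charge in a large region has Gaussian fluctuations with variance proportional to the perimeter, and that large charge fluctuations obey the Jancovici–Lebowitz–Manificat law, with sharp constants. To our knowledge these statements were previously known only for $\beta=2$.

## 1. Introduction

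Immerse $N$ unit charges in a uniform planar background of the opposite sign. At inverse temperature $\beta$ their positions have probability density proportional to
$$
\prod_{i<j}|z_i-z_j|^\beta\,\prod_{i}e^{-\beta|z_i|^2/2}. \tag{1.1}
$$
This is the *two-dimensional one-component plasma*. We write $X_N$ for the resulting point process, $X_N(A)$ for the number of its points in $A$, and $\rho_N$ for its intensity. The closed disc of center $z$ and radius $R$ is $D(z,R)$, and $D_R=D(0,R)$. For large $N$ the charges fill $D_{\sqrt N}$ with density $1/\pi$. Each charge should be screened by a nearby deficit of other charges, so that $X_N(A)$ fluctuates only along the boundary of $A$.

At $\beta=2$ an algebraic fact supports this picture. A polynomial has the *half-plane property* if it is identically zero, or is nonzero whenever all its variables have positive real part. Given distinct points $z_1,\dots,z_m\in\mathbb C$ and an integer $0\le k\le m$, put
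$$
P_\beta(x)=\sum_{|S|=k}\ \prod_{\substack{i<j\\ i,j\in S}}|z_i-z_j|^\beta\ \prod_{i\in S}x_i . \tag{1.2}
$$
By the Cauchy–Binet formula, $P_2(x)=\det(V\,\mathrm{diag}(x)\,V^*)$, where $V$ is the $k\times m$ Vandermonde matrix. If all $\operatorname{Re}x_i>0$ and $\psi\ne0$, then $\sum_i x_i|(V^*\psi)_i|^2$ has positive real part. The matrix is therefore nonsingular, and $P_2$ has the half-plane property. This is the energy argument of Choe, Oxley, Sokal and Wagner [5, Theorem 8.1].

For other values of $\beta$ there is no determinant. But lowering $\beta$ is physically the same as filling the plane with a dielectric. A dielectric can be made from an array of conductors, and a conductor can be made from a large number of mobile charges. This reasoning can be turned into a proof:

**Theorem 1.1.** *If $0<\beta\le2$, then $P_\beta$ has the half-plane property for all choices of $k$ and $z_1,\dots,z_m$. For each $\beta>2$ this fails for some choice with $m=4$.*

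Our purpose is to use Theorem 1.1 to answer three old questions about (1.1).

**Question 1.2.** Does $X_N$ converge as $N\to\infty$, and is the limit the same throughout the bulk?

**Question 1.3** (Martin and Yalcin [17]). Is the number of charges in a large region asymptotically normal, with variance proportional to the perimeter?

**Conjecture 1.4** (Jancovici, Lebowitz and Manificat [11]). *In the infinite system, the probability that the number of charges in $D_R$ differs from $R^2$ by at least $R^\alpha$ is $\exp(-R^{\varphi(\alpha)+o(1)})$. Here $\varphi(\alpha)$ equals $2\alpha-1$ for $\frac12<\alpha\le1$, equals $3\alpha-2$ for $1\le\alpha\le2$, and equals $2\alpha$ for $\alpha\ge2$.*

For $\beta=2$ (the Ginibre ensemble) the answers follow from exact formulae [8, 20]. The analogue of Conjecture 1.4 for zeros of the Gaussian entire function is proved in [18]. Martin and Yalcin derived their law from clustering hypotheses.

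For general $\beta$, the closest results we know are these. Smooth linear statistics satisfy a central limit theorem [2, 15]. Armstrong and Serfaty [1] obtained limits along subsequences, and Leblé [14] studied their rigidity and translation invariance. Leblé [13] proved that the number variance in a bulk disc is $o(R^2)$, gaining a power of $\log R$, whereas the predicted order is $R$. Thoma [21] proved upper bounds of the conjectured type for large overcrowding.

We settle all three questions for $0<\beta\le2$. **From now on $\beta$ is fixed in this range**, and constants may depend on it.

**Theorem 1.5.** *There is a point process $X$ with the following properties.*

*(a) If $\tau<1$ and $|z_N|\le\tau\sqrt N$, then $X_N-z_N\to X$ in total variation on every bounded set.*

*(b) $X$ is isometry-invariant and mixing, with intensity $1/\pi$. Moreover $\rho_N\le\rho_{N+1}\le1/\pi$ everywhere.*

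*(c) The two-point function of $X$ is $\frac1\pi\big(\frac1\pi-\kappa(y-x)\big)$, where $\kappa$ is a radial probability density with finite second moment.*

Thus $\kappa$ is the screening cloud. Let $\ell=\int|u|\kappa(u)\,du$ be its mean radius.

**Theorem 1.6.** *Let $A$ be a bounded Borel set of positive area and finite perimeter. As $R\to\infty$,*
$$
\operatorname{Var}X(RA)\sim\frac{\ell}{\pi^2}\operatorname{Per}(A)\,R ,
$$
*and $X(RA)$ is asymptotically normal. Both statements also hold for $X_N(z_N+R_NA)$ whenever $R_N\to\infty$ and $z_N+R_NA\subseteq D_{\tau\sqrt N}$ for a fixed $\tau<1$. The mean is then $R_N^2|A|/\pi+O(1)$.*

**Theorem 1.7.** *Let $f(x)=|2x^2\log x-(x-1)(3x-1)|$. Uniformly in $R\ge2$ and integers $k\ge0$,*
$$
-\log\mathbb P\big(X(D_R)=k\big)=\frac\beta8R^4f(k/R^2)+O\big((1+|k-R^2|)\log(R^2+k)\big).
$$

**Corollary 1.8.** *Conjecture 1.4 holds for $0<\beta\le2$. More precisely,*
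$$
-\log\mathbb P\big(|X(D_R)-R^2|\ge R^\alpha\big)\sim
\begin{cases}
\frac{\pi}{4\ell}R^{2\alpha-1}&\text{if }\frac12<\alpha<1,\\[1mm]
\frac{\beta}{12}R^{3\alpha-2}&\text{if }1<\alpha<2,\\[1mm]
\frac{\beta(\alpha-2)}4R^{2\alpha}\log R&\text{if }\alpha>2.
\end{cases}
$$

We do not settle these questions for $\beta>2$, where Theorem 1.1 shows that our method must stop. This threshold agrees with Jancovici's expansion about $\beta=2$ [10], which indicates that the pair correlation starts to oscillate there.

Section 2 collects the facts we need about polynomials, and Section 3 proves Theorem 1.1. Sections 4, 5 and 6 treat the thermodynamic limit, the perimeter law and large fluctuations, respectively. Section 7 lists some open questions.

## 2. The half-plane property and negative dependence

**Lemma 2.1.** *(a) The half-plane property is preserved by positive rescaling of the variables, and by coefficientwise limits of bounded degree.*

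*(b) Suppose that $\sum_jP_jy^j$ has the half-plane property, where the $P_j$ do not involve the variable $y$. Then so do $P_j$ and $P_j+yP_{j+1}$, for every $j$.*

Part (a) follows from Hurwitz's theorem. Part (b) is [5, Corollary 2.10 and Lemma 3.5] followed by a rescaling of $y$. The cited lemma is due to Fettweis and Basu.

A random vector is *negatively associated* if increasing functions of disjoint sets of its coordinates have nonpositive covariance. A *Bernoulli sum* is a finite sum of independent $\{0,1\}$-valued variables.

**Lemma 2.2.** *Let $S$ be a random $k$-subset of a finite set, and suppose that $\mathbb E\prod_{i\in S}x_i$ has the half-plane property. Then the indicator vector of $S$ is negatively associated, and each $|S\cap A|$ is distributed as a Bernoulli sum.*

*Proof.* By homogeneity the polynomial is also nonzero on the product of upper half-planes. Negative association is then the theorem of Borcea, Brändén and Liggett [3, Theorem 4.9].

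Any $y\notin(-\infty,0]$ is a ratio $u/v$ of two numbers with positive real part. Setting $x_i=u$ on $A$ and $x_i=v$ elsewhere gives $\mathbb E\,y^{|S\cap A|}\ne0$. This generating function therefore splits into linear factors with nonnegative coefficients. $\square$

We shall use two properties of a Bernoulli sum $Y$ with variance $\sigma^2$. First, $\psi(t)=\log\mathbb Ee^{t(Y-\mathbb EY)}$ satisfies $|\psi'''|\le\psi''$, as one checks summand by summand. Hence
$$
e^{-|t|}\sigma^2t^2/2\ \le\ \psi(t)\ \le\ e^{|t|}\sigma^2t^2/2 . \tag{2.1}
$$
Second, if $\mathbb EY$ is an integer $k\ge1$, then $k$ is a mode of $Y$ [7]. Since $\sigma^2\le k$, Chebyshev's inequality gives
$$
\mathbb P(Y=k)\ge c/\sqrt k \tag{2.2}
$$
with an absolute constant $c>0$.

## 3. The dielectric construction

Both physical ingredients of this section are classical. Rayleigh [19] studied the effective medium formed by a square array of conducting cylinders. The weakening of the logarithmic interaction by polarizable objects underlies the work of Kosterlitz and Thouless [12].

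Fix $0<r<\frac12$. For $a\in\mathbb Z^2\subset\mathbb C$, let $\Gamma_a$ be the circle of radius $r$ about $a$, and let $\sigma_a$ be its uniform probability measure. Call $n:\mathbb Z^2\to\mathbb Z$ *neutral* if it has finite support and sum zero. For a finite set $\Lambda$ containing the support of such an $n$, define
$$
E_\Lambda(n)=\inf_\nu I(\nu),\qquad I(\nu)=-\iint\log|w-w'|\,d\nu(w)\,d\nu(w').
$$
Here $\nu=\sum_{a\in\Lambda}\nu_a$, and $\nu_a$ has a smooth real density on $\Gamma_a$ with total mass $n_a$. We recall that $I(\nu)>0$ for every nonzero $\nu$ of this kind.

### 3.1. Conductors from a determinant

**Proposition 3.1.** *Let $a_0,a_1,\dots,a_m$ be distinct points of $\Lambda$. For a $k$-subset $S$ of $\{1,\dots,m\}$, put $n^S=\sum_{i\in S}\delta_{a_i}-k\delta_{a_0}$. Then $\sum_Se^{-E_\Lambda(n^S)}\prod_{i\in S}x_i$ has the half-plane property.*

*Proof.* We proceed in four steps.

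(a) *Coordinates.* On $\Gamma_a$ write $w=a+r\zeta$. Put $p_{a,j}=\int\zeta^jd\nu_a$, so that $p_{a,0}=n_a$. Because $2r<1$, the function $\log(a-b+r\zeta-r\zeta')$ is holomorphic near the closed unit bidisc whenever $a\ne b$. Its Taylor coefficients $A^{ab}_{jl}$ therefore decay exponentially in $j+l$. Order $\Lambda$ and set
$$
B_n(p)=\sum_{a<b}\ \sum_{j,l\ge0}A^{ab}_{jl}\,p_{a,j}\,p_{b,l}.
$$
Then
$$
I(\nu)=-\sum_an_a^2\log r+\sum_a\sum_{j\ge1}\frac{|p_{a,j}|^2}{j}-2\operatorname{Re}B_n(p). \tag{3.1}
$$

(b) *The determinant.* Let $M$ be a large integer, and put $W(w)=\prod_{b\in\Lambda\setminus\{a\}}|w-b|^{-2M}$ for $w\in\Gamma_a$. The matrices
$$
G_a=\Big(\int w^j\bar w^{\,l}\,W\,d\sigma_a\Big)_{0\le j,l<M|\Lambda|}
$$
are positive definite. By the energy argument, $Q_M(y)=\det\sum_ay_aG_a$ has the half-plane property.

Let $n$ be neutral and put $m_a=M+n_a$. By the integral form of the Cauchy–Binet formula, the coefficient of $\prod y_a^{m_a}$ in $Q_M$ is
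$$
\frac1{\prod m_a!}\int\prod_{i<j}|w_i-w_j|^2\prod_iW(w_i),
$$
where $m_a$ of the points $w_i$ are integrated against $\sigma_a$.

Write the counting measure of the points on $\Gamma_a$ as $M\sigma_a+\nu_a$. Outside $\Gamma_b$ we have $\int\log|w-w'|\,d\sigma_b(w')=\log|w-b|$. So, up to a constant, the factors $W$ cancel all interactions between different circles that involve a term $M\sigma_b$. What remains of these interactions is $|e^{B_n(p)}|^2$.

The points on $\Gamma_a$ contribute $r^{m_a(m_a-1)}$ times the eigenvalue law of a Haar unitary matrix of size $m_a$. Also $\sum m_a(m_a-1)=|\Lambda|M(M-1)+\sum n_a^2$. Hence the coefficient equals
$$
c_M\;r^{\sum n_a^2}\;\mathbb E_M|e^{B_n(p)}|^2, \tag{3.2}
$$
where $c_M>0$ does not depend on $n$. Under $\mathbb E_M$ we have $p_{a,j}=\operatorname{tr}U_a^j$ for $j\ge1$, with independent Haar unitaries $U_a$ of size $m_a$.

(c) *The limit $M\to\infty$.* We follow the Schur-function proof of Szegő's theorem [4]. Under $\mathbb E_\infty$, let the $p_{a,j}$ with $j\ge1$ be independent rotation-invariant complex Gaussians with $\mathbb E_\infty|p_{a,j}|^2=j$.

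Give $p_{a,j}$ degree $j$, and expand $F=e^{B_n}$ into homogeneous polynomials $F_d$. Both laws are invariant under $p_{a,j}\mapsto e^{ijt}p_{a,j}$. Parseval's identity in $t$ therefore gives $\mathbb E|F|^2=\sum_d\mathbb E|F_d|^2$ for each of them.

Regard products of Schur functions $\prod_as_{\lambda_a}$ as polynomials in the $p_{a,j}$. They form a basis of these polynomials that is orthonormal under $\mathbb E_\infty$. Under $\mathbb E_M$, the products in which each $\lambda_a$ has at most $m_a$ rows are orthonormal, and the others vanish. Thus $\mathbb E_M|F|^2\uparrow\mathbb E_\infty|F|^2$.

To evaluate the limit, view $\xi=(p_{a,j}/\sqrt j)_{j\ge1}$ as a vector in a real $\ell^2$ space, and write
$$
2\operatorname{Re}B_n=b_n+2\langle v_n,\xi\rangle+\langle\xi,T\xi\rangle .
$$
The symmetric operator $T$ does not depend on $n$. Its entries decay exponentially, so it is of trace class. An eigenvector of $T$ with eigenvalue at least 1 would decay exponentially. By (3.1) with $n=0$, it would then define a smooth $\nu\neq0$ with $I(\nu)\le0$. Hence $1-T$ is positive and invertible, and
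$$
\mathbb E_\infty|F|^2=\det(1-T)^{-1/2}\exp\big(b_n+\langle v_n,(1-T)^{-1}v_n\rangle\big).
$$
Minimizing (3.1) over $\xi$ gives
$$
E_\Lambda(n)=-\sum n_a^2\log r-b_n-\langle v_n,(1-T)^{-1}v_n\rangle .
$$
So (3.2), divided by $c_M$, tends to $\det(1-T)^{-1/2}e^{-E_\Lambda(n)}$.

(d) *Extraction.* Apply Lemma 2.1(b) to $Q_M$ in each variable. Keep the exponents $M$ and $M+1$ at $a_1,\dots,a_m$, the exponent $M-k$ at $a_0$, and the exponent $M$ elsewhere. Since $Q_M$ is homogeneous of degree $M|\Lambda|$, exactly the terms with $n=n^S$ survive. Divide by $c_M$ and let $M\to\infty$. $\square$

### 3.2. The infinite array

**Proposition 3.2.** *There are an even function $g$ on $\mathbb Z^2$ and a number $\varepsilon(r)>0$ such that, for every neutral $n$,*
$$
\lim_{\Lambda\uparrow\mathbb Z^2}E_\Lambda(n)=-\sum_{a<b}n_an_b\,g(a-b),
$$
*and*
$$
g(a)=\frac2{\varepsilon(r)}\log|a|+\mathrm{const}+o(1)\qquad(|a|\to\infty).
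$$
*As $r$ varies, $\varepsilon(r)$ takes every value in $(1,\infty)$.*

*Proof.* (a) *The cell problem.* Let $\mathcal Q=[-\frac12,\frac12]^2$. For $\theta\in\mathbb R^2$, let $\phi(\theta)$ be the minimum of $\frac1{2\pi}\int_{\mathcal Q}|\nabla u|^2$ over complex $u\in H^1_{\rm loc}$ satisfying
$$
u(z+a)=e^{i\theta\cdot a}u(z)\quad(a\in\mathbb Z^2),\qquad u=1\text{ on }D_r .
$$
Let $\chi$ be a smooth cutoff, equal to 1 on $D_r$ and supported inside $\mathcal Q$. On $\mathcal Q$ we can write $u=\chi+e^{i\theta\cdot z}v$, where $v$ is periodic and vanishes on $D_r$. The form $\int_{\mathcal Q}|(\nabla+i\theta)v|^2$ is coercive on such $v$, by Poincaré's inequality, and all the data are analytic in $\theta$. So the minimizer $u_\theta$ and the function $\phi$ are real-analytic.

Moreover $\phi(0)=0$, and $\phi$ is invariant under rotation by $\pi/2$. We may therefore define $\varepsilon(r)$ by
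$$
2\pi\phi(\theta)=\varepsilon(r)|\theta|^2+O(|\theta|^4). \tag{3.3}
$$
Apply the Cauchy–Schwarz inequality on the horizontal and vertical segments joining neighboring discs. This gives
$$
2\pi\phi(\theta)\ge\gamma(r)\sum_{j=1}^2|e^{i\theta_j}-1|^2,\qquad \gamma(r)=\int_{-r}^r\frac{dy}{1-2\sqrt{r^2-y^2}} . \tag{3.4}
$$
Hence $\varepsilon(r)\ge\gamma(r)>0$, and $\varepsilon(r)\to\infty$ as $r\uparrow\frac12$.

For $r\le\frac14$, let $\Psi$ send $a+se^{it}$ to $a+2(s-r)_+e^{it}$ when $s\le2r$, and fix all other points. This map is 2-Lipschitz. The trial function $e^{i\theta\cdot\Psi}$ gives $\varepsilon(r)\le1+16\pi r^2$.

Finally, the arrays with radii $r$ and $r'$ are related by a homeomorphism that commutes with lattice translations and whose bi-Lipschitz constant tends to 1 as $r'\to r$. Thus $\varepsilon$ is continuous, and it takes every value in $(1,\infty)$.

(b) *Duality.* Let $\mathcal H$ be the Hilbert space of real functions on the plane, modulo constants, with $\|u\|^2=\frac1{2\pi}\int|\nabla u|^2<\infty$. For $\nu$ of total mass zero, the potential $U_\nu=-\int\log|\cdot-w|\,d\nu(w)$ satisfies $\langle U_\nu,u\rangle=\int u\,d\nu$ and $\|U_\nu\|^2=I(\nu)$.

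Consider the potentials of those $\nu$ that have zero mass on each circle. Their orthogonal complement is the space $\mathcal V_\Lambda$ of functions taking a constant value $u_a$ on $\Gamma_a$ for each $a\in\Lambda$. So $E_\Lambda(n)$ is the squared norm of the projection of $U_{\sum n_a\sigma_a}$ onto $\mathcal V_\Lambda$. Projections onto decreasing subspaces converge strongly, whence
$$
E(n):=\lim_\Lambda E_\Lambda(n)=\sup_u\Big(2\sum_an_au_a-\|u\|^2\Big), \tag{3.5}
$$
the supremum being over all $u\in\mathcal H$ that are constant on each circle.

We may restrict (3.5) to functions that are constant on each disc. By truncation we may take them bounded. We may also take them compactly supported. To see this, multiply by a logarithmic cutoff between radii $L$ and $L^2$, composed with a Lipschitz map that commutes with lattice translations and collapses each disc to its center. These multipliers are constant on each disc, and their norms tend to 0 as $L\to\infty$.

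(c) *Fourier analysis.* Write $\langle\cdot\rangle$ for the average over $\theta\in[-\pi,\pi]^2$, and $\hat u(\theta)=\sum_au_ae^{-i\theta\cdot a}$. Let $u\in H^1(\mathbb R^2)$ be constant on each disc. Its Bloch transform $\sum_ae^{-i\theta\cdot a}u(z+a)$ has the quasi-periodicity in (a), and equals $\hat u(\theta)$ on $D_r$.

Parseval's identity gives $\|u\|^2\ge\langle\phi|\hat u|^2\rangle$. For any finitely supported sequence $(u_a)$, equality is attained by $u=\langle\hat u(\theta)u_\theta\rangle$. By (3.4) and neutrality, $|\hat n|^2/\phi$ is bounded. Since trigonometric polynomials are dense in $L^2(\phi\,d\theta)$, formula (3.5) becomes
$$
E(n)=\langle|\hat n|^2/\phi\rangle=-\sum_{a<b}n_an_b\,g(a-b),\qquad g(a)=\langle2(1-\cos\theta\cdot a)/\phi\rangle .
$$

By (3.3) and (3.4), $1/\phi$ differs by a bounded function from $2\pi\mathbf 1_{|\theta|\le1}/(\varepsilon(r)|\theta|^2)$. The bounded part contributes $\mathrm{const}+o(1)$ to $g(a)$, by the Riemann–Lebesgue lemma. The other part contributes
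$$
\frac2{\varepsilon(r)}\int_0^{|a|}\frac{1-J_0(s)}s\,ds=\frac2{\varepsilon(r)}\log|a|+\mathrm{const}+o(1),
$$
where $J_0$ is the Bessel function. $\square$

### 3.3. Proof of Theorem 1.1

The case $\beta=2$ was treated in the Introduction. For $0<\beta<2$, choose $r$ with $\varepsilon(r)=2/\beta$. By Propositions 3.1 and 3.2, the polynomial
$$
\sum_{|S|=k}\ \prod_{\substack{i<j\\ i,j\in S}}e^{g(a_i-a_j)}\ \prod_{i\in S}e^{-kg(a_i-a_0)}x_i
$$
has the half-plane property. Remove the factors $e^{-kg(a_i-a_0)}$ by rescaling. Now let $a_i$ be a lattice point nearest to $Lz_i$. As $L\to\infty$ we have $e^{g(a_i-a_j)}\sim cL^\beta|z_i-z_j|^\beta$, with $c>0$ independent of $i$ and $j$. Dividing by $(cL^\beta)^{\binom k2}$ and passing to the limit gives $P_\beta$.

For $\beta>2$, take $k=2$ and the points $1,i,-1,-i$. Then
$$
P_\beta(u,v,u,v)=2^\beta(u^2+v^2)+4\cdot2^{\beta/2}uv .
$$
The discriminant is negative, so this vanishes at a nonreal ratio $u/v$. Such a ratio is attained with $\operatorname{Re}u>0$ and $\operatorname{Re}v>0$. $\square$

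## 4. The thermodynamic limit

### 4.1. Continuous gases

Let $\mu$ be a finite positive measure on $\mathbb C$ with infinite support and all moments finite. Let $Y_{N,\mu}$ be the $N$-point process with law proportional to $\prod_{i<j}|z_i-z_j|^\beta\,d\mu^{\otimes N}$.

**Proposition 4.1.** *The counts of $Y_{N,\mu}$ in disjoint Borel sets are negatively associated, and each count is distributed as a Bernoulli sum.*

*Proof.* We may assume that the sets form a finite partition of $\mathbb C$. Choose finitely valued Borel maps $T_j$ that send each part into itself, with $T_jz\to z$ and $|T_jz|\le|z|+C$. For the image of $\mu$ under $T_j$, both claims follow from Theorem 1.1 and Lemma 2.2, since the masses of the atoms merely rescale the variables. The laws of the count vectors converge by dominated convergence, and both properties pass to the limit. $\square$

**Remark.** The measure $\mu$ may be carried by a line or a circle. So Proposition 4.1 also covers the one-dimensional $\beta$-ensembles with $\beta\le2$.

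Write $Y\preceq Y'$ if, for any finitely many disjoint bounded Borel sets, the count vector of $Y$ is stochastically dominated by that of $Y'$. In a monotone coupling, two count vectors agree whenever their totals agree. Refining partitions of a bounded set $B$, we see that $Y\preceq Y'$ implies
$$
d_{\rm TV}(Y|_B,Y'|_B)\le\mathbb EY'(B)-\mathbb EY(B). \tag{4.1}
$$

**Lemma 4.2.** *If $\mu$ has no atoms, then $Y_{N,|z-a|^{\beta j}\mu}\preceq Y_{N+j,\mu}$ for all $a\in\mathbb C$ and all integers $j\ge1$.*

*Proof.* Consider $Y_{N+1,\mu+\delta_a}$. Given that $a$ is occupied, the other points have the law of $Y_{N,|z-a|^\beta\mu}$. Given that $a$ is empty, the points have the law of $Y_{N+1,\mu}$. Negative association gives the case $j=1$, and the general case follows by induction. $\square$

Now suppose that $d\mu=w\,dz$, where $w(z)=e^{-\beta|z|^2/2+t\mathbf 1_{D_R}(z)}$. The case $t=0$ is $X_N$. Let $\rho$ and $\rho^{(2)}$ be the one- and two-point functions, and define
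$$
\tilde\rho=\rho/w,\qquad \kappa_z(y)=\rho(y)-\rho^{(2)}(z,y)/\rho(z).
$$
The function $\tilde\rho(z)$ is a positive mixture of products $\prod_j|z-z_j|^\beta$, so it is positive, continuous and subharmonic. Likewise $\rho^{(2)}(z,y)/(w(z)w(y))$ is continuous. Proposition 4.1 therefore gives $\rho^{(2)}(z,y)\le\rho(z)\rho(y)$ everywhere, and so
$$
0\le\kappa_z\le\rho,\qquad\int\kappa_z=1. \tag{4.2}
$$

Given a charge at $z_0$, the other charges have intensity $\rho-\kappa_{z_0}$. The ratio $\tilde\rho(z)/\tilde\rho(z_0)$ is the conditional expectation of $\prod_j(|z-z_j|/|z_0-z_j|)^\beta$. By Jensen's inequality,
$$
\log\frac{\tilde\rho(z)}{\tilde\rho(z_0)}\ \ge\ \beta\int\log\frac{|z-y|}{|z_0-y|}\,(\rho-\kappa_{z_0})(y)\,dy . \tag{4.3}
$$
We shall average (4.3) over circles, a device related to those of [16, 21]. It is effective here because, by (4.2), the correction $\kappa_{z_0}$ is a probability density.

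### 4.2. Proof of Theorem 1.5

(a) *A uniform bound on the density.* Take $t=0$ and average (4.3) over the circle $|z-z_0|=s$:
$$
\operatorname*{avg}_{|z-z_0|=s}\log\frac{\rho_N(z)}{\rho_N(z_0)}\ \ge\ -\frac{\beta s^2}2+\beta\int\log^+\frac s{|y-z_0|}\,(\rho_N-\kappa_{z_0})(y)\,dy. \tag{4.4}
$$
Let $K=\max\rho_N$. Since $\int\log^+(s/|y|)\,dy=\pi s^2/2$, it follows from (4.2) that
$$
\int\log^+\frac s{|y-z_0|}\,\kappa_{z_0}(y)\,dy\le\log^+(s\sqrt K)+\frac\pi2 . \tag{4.5}
$$
Choose $z_0$ with $\rho_N(z_0)=K$. The integral in (4.4) is nonnegative. So by Jensen's inequality, the mean of $\rho_N$ over each circle of radius $s\le1$ about $z_0$ is at least $K/e$. On the other hand, the left side of (4.4) is nonpositive. Taking $s=1$ we obtain
$$
\frac{\pi K}{2e}\le\frac12+\frac\pi2+\frac12\log^+K .
$$
Hence $K\le K_0$ for an absolute constant $K_0$.

(b) *Existence and invariance.* Apply Lemma 4.2 with $d\mu=e^{-\beta|z|^2/2}dz$. Up to normalization, the extra weight is $|1-z/a|^{\beta j}$. Taking $j=1$ and $a\to\infty$ gives $X_N\preceq X_{N+1}$. In particular $\rho_N$ increases with $N$. By (a) and (4.1), $X_N$ converges in total variation on bounded sets to a point process $X$, and $X_N\preceq X$.

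Next fix $v\ne0$, take $a=-j/\bar v$, and let $j\to\infty$. The extra weight tends to $e^{\beta\operatorname{Re}(\bar vz)}$ and is bounded by $e^{\beta|v||z|}$. The corresponding gas thus converges to the translate $X_N+v$, so that $X_N+v\preceq X$. It follows that $X+v\preceq X$. The same holds for $-v$, so $X$ is translation-invariant. Invariance under rotations and reflections is inherited from $X_N$.

(c) *The intensity.* Let $\rho_\infty$ be the constant intensity of $X$. Use (4.4) and (4.5) with $z_0=0$, noting that $\rho_1(0)\le\rho_N(0)$ and $\rho_N\le K_0$. Letting $N\to\infty$ gives $\rho_\infty\pi s^2/2\le s^2/2+O(\log s)$ for large $s$. Thus $\rho_\infty\le1/\pi$, and the deficit $d_N=1/\pi-\rho_N$ is nonnegative everywhere.

Rescaling the variables in (1.1) shows that $\int|z|^2\rho_N=N(N-1)/2+2N/\beta$. Equivalently,
$$
\int(|z|^2-N)\Big(\rho_N-\tfrac1\pi\mathbf 1_{D_{\sqrt N}}\Big)dz=\Big(\frac2\beta-\frac12\Big)N .
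$$
The integrand is nonnegative, so
$$
\int_{D_{\tau\sqrt N}}d_N\le\frac2{\beta(1-\tau^2)}\qquad(\tau<1). \tag{4.6}
$$
Since $d_N\ge1/\pi-\rho_\infty$, this forces $\rho_\infty=1/\pi$.

(d) *Convergence throughout the bulk.* By (4.1) and translation invariance, it suffices to show that $\int_{D(z_N,L)}d_N\to0$ for each fixed $L$. Along a subsequence where $z_N$ is bounded, this is monotone convergence. Along a subsequence where $|z_N|\to\infty$, the disc has an unbounded number of disjoint rotations about the origin. Since $d_N$ is radial, (4.6) with a slightly larger $\tau$ gives the claim.

(e) *The screening cloud.* Put $c_N(x,y)=\rho_N(x)\kappa_x(y)$, which is symmetric and nonnegative. Under (1.1), $\sum z_i$ is a centered complex Gaussian with $\mathbb E|\sum z_i|^2=2N/\beta$. Since $\int c_N(x,y)\,dy=\rho_N(x)$, this says that
$$
\iint|x-y|^2c_N(x,y)\,dx\,dy=4N/\beta .
$$
By averaging, there is $z_N\in D_{\sqrt N/2}$ such that
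$$
\int_{D(z_N,1)}\int|x-y|^2c_N(x,y)\,dy\,dx\le16/\beta . \tag{4.7}
$$

Counts are Bernoulli sums, so $\mathbb Ee^{sX_N(B)}\le\exp((e^s-1)|B|/\pi)$ for $s\ge0$. Together with (d), this shows that the two-point measures of $X_N-z_N$ converge on bounded sets to that of $X$. The limit is isometry-invariant and has density at most $1/\pi^2$. It therefore has the form stated in Theorem 1.5(c), with $\kappa\ge0$ radial.

The measures $\mathbf 1_{D_1}(x)\,c_N(z_N+x,z_N+y)\,dx\,dy$ have total mass tending to 1, and they are tight by (4.7). Their limit is $\frac1\pi\mathbf 1_{D_1}(x)\kappa(y-x)\,dx\,dy$. Hence $\int\kappa=1$ and $\int|u|^2\kappa\le16/\beta$.

(f) *Mixing.* Negative association passes to $X$. Let $A$ and $B$ be bounded, and let $v$ be so large that $A$ and $B+v$ are disjoint. Let $F$ and $G$ be indicators of increasing events in the counts of finite partitions of $A$ and $B+v$, respectively. Then $X(A)-F$ and $X(B+v)-G$ are also increasing. Consequently
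$$
0\ge\operatorname{Cov}(F,G)\ge\operatorname{Cov}(X(A),X(B+v))=-\frac1\pi\int_A\int_{B+v}\kappa(y-x)\,dy\,dx .
$$
The right side tends to 0 as $|v|\to\infty$. Such events are closed under intersection and generate the $\sigma$-field, so $X$ is mixing. $\square$

## 5. The perimeter law

*Proof of Theorem 1.6.* Since $\int\kappa=1$,
$$
\operatorname{Var}X(RA)=\frac{R^2}\pi\int\kappa(u)\,\big|A\setminus(A-u/R)\big|\,du .
$$
For a set of finite perimeter, $R\,|A\setminus(A-u/R)|$ is at most $\frac12|u|\operatorname{Per}(A)$. It converges to $\frac12\int_{\partial^*A}|u\cdot\mathbf n|$, where $\mathbf n$ is the normal to the reduced boundary [9]. The average of this limit over directions of $u$ is $|u|\operatorname{Per}(A)/\pi$. Dominated convergence gives the asymptotics of the variance.

By the uniform exponential moments, inequality (2.1) passes from $X_N(B)$ to $X(B)$ for every bounded $B$. It implies asymptotic normality whenever the variance diverges. This route from real zeros to Gaussian counts goes back, for determinantal processes, to [6].

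Finally, let $B_N=z_N+R_NA\subseteq D_{\tau\sqrt N}$. By (4.6) we can couple $X_N(B_N)\le X(B_N)$ so that the difference has bounded expectation. This gives the assertion about the mean. It also shows that $X_N(B_N)$, centered and divided by the standard deviation of $X(B_N)$, is asymptotically standard normal. In particular $\operatorname{Var}X_N(B_N)\to\infty$. By (2.1), $X_N(B_N)$ is then also asymptotically standard normal in its own normalization. The ratio of the two variances must therefore tend to 1. $\square$

## 6. Large charge fluctuations

Fix $R\ge2$, and tilt (1.1) by $e^{tX_N(D_R)}$ as in Section 4.1. The tilted density $\rho$ is radial. Put $n(u)=\int_{D_u}\rho$ and $n=n(R)$. As $t$ runs over $\mathbb R$, the mean $n$ increases continuously and strictly from 0 to $N$. We shall determine the inverse function up to a logarithmic error. Define
$$
h(n)=n\log(n/R^2)-n+R^2\ \ge0 .
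$$

**Proposition 6.1.** *Suppose that $n\ge\frac14$, put $M=R^2+n$, and suppose that $\int_{D_{3\sqrt M}}d_N\le1$. Then*
$$
t=\operatorname{sgn}(n-R^2)\,\frac\beta2h(n)+O(\log M),
$$
*with an implied constant depending only on $\beta$.*

*Proof.* (a) *Mass bounds.* By negative association, $\rho-\rho_N$ has constant sign outside $D_R$. Its integral there has absolute value $|n-\mathbb EX_N(D_R)|\le M$. Using $\rho_N\le1/\pi$ and the hypothesis on $d_N$, we obtain
$$
n(4\sqrt M)\le18M,\qquad n(3\sqrt M)-n\ge6M . \tag{6.1}
$$

(b) *An approximate Poisson–Boltzmann equation.* Let $r,r'\in[\frac12,3\sqrt M]$ and $|z_0|=r'$. Average (4.3) over $|z|=r$. Since $\rho$ is radial, we get
$$
\log\frac{\tilde\rho(r)}{\tilde\rho(r')}\ge\beta\int_{r'}^r\frac{n(u)}u\,du-\beta\int\log\frac{\max(r,|y|)}{|z_0-y|}\,\kappa_{z_0}(y)\,dy .
$$
The last logarithm is at most $\log2$ if $|y|\ge6\sqrt M$. Otherwise it is at most
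$$
\log(6M^{3/2})+\log^+\frac1{M|z_0-y|}.
$$
To integrate the second term, we replace $\kappa_{z_0}$ by $\rho$ and average over the argument of $z_0$. If the angle between $z_0$ and $y$ is $\vartheta\in[-\pi,\pi]$, then $|z_0-y|\ge r'|\vartheta|/\pi$. The angular average of the term is therefore at most $1/(Mr')\le2/M$, and it vanishes for $|y|>4\sqrt M$. By (6.1), the term contributes at most 36.

The integral against $\kappa_{z_0}$ is thus bounded above by $O(\log M)$. Interchanging $r$ and $r'$, we conclude that there is a number $c$ such that
$$
\log\rho(r)=c+t\,\mathbf 1_{r\le R}+\Phi(r)+O(\log M),\qquad\Phi(r)=\beta\int_R^r\frac{n(u)-u^2}u\,du , \tag{6.2}
$$
throughout $[\frac12,3\sqrt M]$.

(c) *The size of $\rho$.* Let $J$ be either $[\frac12,R]$ or $[R,3\sqrt M]$. On the second interval we use limits from the right at $R$.

By (6.1) we have $|\Phi'|=O(M)$. So by (6.2), $\log\rho$ varies by $O(\log M)$ on any subinterval of $J$ of length $1/M$. The corresponding annulus has mass at most $18M$. Hence
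$$
\log\rho\le O(\log M)\quad\text{on }J. \tag{6.3}
$$

We also have $\rho\ge1/(20M)$ somewhere on $J$. On the outer interval this follows from (6.1). For the inner interval, $n\ge\frac14$ gives $\rho(r)\ge1/(4\pi M)$ for some $r\le R$. If this $r$ is below $\frac12$, then $\rho(\frac12)\ge e^{-1/4}\rho(r)$, because the radial subharmonic function $\tilde\rho$ is nondecreasing.

(d) *Conclusion.* Put
$$
\Phi_0(r)=\beta\int_R^r\frac{n-u^2}{u}\,du .
$$
Since $n(u)$ is nondecreasing, $\Phi\ge\Phi_0$ on both sides of $R$. Let $r_*$ be the point of $J$ nearest to $R$ at which $\rho\ge1/(20M)$. Between $R$ and $r_*$ we have $|n(u)-n|\le9\pi/20$. Hence $\Phi(r_*)\le\Phi_0(r_*)+O(\log M)$.

Write $c_J=c+t$ for the inner interval and $c_J=c$ for the outer one. Evaluating (6.2) at $r_*$ gives $c_J\ge-\max_J\Phi_0-O(\log M)$. Evaluating it at a maximizer of $\Phi_0$, and using (6.3), gives $c_J\le-\max_J\Phi_0+O(\log M)$. Therefore
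$$
t=\max_{[R,3\sqrt M]}\Phi_0-\max_{[1/2,R]}\Phi_0+O(\log M).
$$
The function $\Phi_0$ vanishes at $R$, increases up to $\sqrt n$, and decreases afterwards. Its maximum is $\Phi_0(\sqrt n)=\frac\beta2h(n)$, and $\sqrt n\in[\frac12,3\sqrt M]$. $\square$

*Proof of Theorem 1.7.* Fix $R$ and $k$, and put $k'=\max(k,\frac14)$ and $n_0=\mathbb EX_N(D_R)$. As $N\to\infty$ we have $n_0\to R^2$. For large $N$, Proposition 6.1 applies to every $n$ between $n_0$ and $k'$.

Let $t(n)$ be the tilt that produces mean $n$, and let $\mathbb P'$ be the law with tilt $t(k')$. The derivative of $\log\mathbb Ee^{tX_N(D_R)}$ is the tilted mean. An integration by parts therefore gives
$$
\log\mathbb P(X_N(D_R)=k)=\log\mathbb P'(X_N(D_R)=k)+(k'-k)\,t(k')-\int_{n_0}^{k'}t(n)\,dn .
$$
Under $\mathbb P'$ the count is a Bernoulli sum with mean $k'$, by Proposition 4.1. If $k\ge1$, the first term on the right is $O(\log(k+1))$ by (2.2), and the second vanishes. If $k=0$, the first lies in $[\log\frac34,0]$ by Markov's inequality, and the second is $O(R^2)$.

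Now insert Proposition 6.1 and let $N\to\infty$. The theorem follows from the identity
$$
\Big|\int_{R^2}^kh(n)\,dn\Big|=\tfrac14R^4f(k/R^2).\qquad\square
$$

*Proof of Corollary 1.8.* The count $X(D_R)$ has mean $R^2$ and variance $\sigma^2\sim2\ell R/\pi$. If $\frac12<\alpha<1$, then $\sigma\ll R^\alpha\ll\sigma^2$. By (2.1) and the Gärtner–Ellis theorem, the logarithm of either tail probability is asymptotic to $-R^{2\alpha}/(2\sigma^2)$.

Now let $\alpha>1$. The function $f$ is monotone on each side of 1. It satisfies $f(x)\sim\frac23|x-1|^3$ as $x\to1$, and $f(x)\sim2x^2\log x$ as $x\to\infty$. So, uniformly over $|k-R^2|\ge R^\alpha$, the ratio of the main term in Theorem 1.7 to $|k-R^2|\log(R^2+k)$ tends to infinity. The sum over these $k$ is therefore governed, on the logarithmic scale, by the values nearest to $R^2$. This gives the other two formulae.

The exponents at $\alpha=1$ and $\alpha=2$ follow from monotonicity in $\alpha$. $\square$

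**Remark.** Taking $k=0$ in Theorem 1.7 gives the hole probability $\exp(-\beta R^4/8+O(R^2\log R))$.

## 7. Open questions

**Question 7.1.** Do Theorems 1.6 and 1.7 hold for $\beta>2$? The screening cloud is expected to change sign there. A natural first step would be to replace (4.2) by a bound on $\int|\kappa_z|$.

**Question 7.2.** Does $\kappa$ decay exponentially for every $0<\beta<2$, as the theory of Debye screening predicts? We have shown only that it has a finite second moment.

**Question 7.3.** Is $X$, suitably rescaled, the bulk limit for all smooth confining potentials? Proposition 4.1 and Lemma 4.2 hold in that generality, but our proof of translation invariance uses the quadratic potential.
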